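\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\numberwithin{equation}{section}

\begin{document}

\title[Linear-time codes on Turing machines]{Good codes and universal hashing in linear time on Turing machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct binary codes of constant rate and constant relative distance that a multitape Turing machine can encode and decode in linear time, and pairwise independent hash functions that it can evaluate in linear time. Both come from expanding permutations that are cheap to carry out on a tape. The same permutations give an elementary probabilistic proof that monotone expanders exist.
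\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Suppose that $N$ bits are written on a tape, and that a Turing machine has to rearrange them. The rotation
\[
u\mapsto u+s \pmod N
\]
is easy: with a spare tape it takes $O(N)$ steps. It is also useless for mixing. Alternated with the lazy random walk on $\zz_N$, it leaves the mixing time at order $N^2$. A typical permutation is the opposite. Chatterjee and Diaconis \cite{cd} showed that it brings the mixing time down to order $\log N$. But it takes about $N\log N$ bits just to name it, and the natural way to carry it out on tapes is to sort.

The same tension appears in coding theory. Spielman's codes \cite{spielman} correct a constant fraction of errors at constant rate, and they are encoded and decoded in linear time, provided that the machine can follow an edge of an expander without traveling along its memory. A Turing machine cannot do this. Is random access really needed? We show that it is not. A counting argument, in which a random bijection has to defeat only a small family of rogue sets, can be run with so little randomness that the resulting permutations cost no more, up to a constant factor, than a rotation.

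The results are stated in Section \ref{results}. Section \ref{review} compares them with the literature and Section \ref{sketch} explains the ideas. The proofs occupy Sections \ref{expsec}--\ref{hashsec}. A by-product about monotone expanders is in Section \ref{monosec}, and Section \ref{open} lists some uses and some questions.

\section{Linear time without random access}\label{results}
A \emph{machine} is a deterministic Turing machine with a finite alphabet and a fixed number of one-dimensional tapes. It receives no advice or precomputed tables, so all running times include the time needed to build the objects that it uses. We write $[N]=\{0,\ldots,N-1\}$, $\log$ for the binary logarithm, and $|x|$ for the number of ones in a string $x$. To \emph{apply} a permutation $f$ of $[N]$ to $x\in\{0,1\}^N$ is to produce the string that has $x(u)$ in position $f(u)$. The \emph{compressed form} of $x=0^{g_0}10^{g_1}1\cdots10^{g_w}$ is the list of its gaps $g_0,\ldots,g_w$, written in binary.

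There are three questions. (a) Can a machine apply the permutations that make up an expander in linear time? (b) Can it encode and decode an asymptotically good code in linear time? (c) Can it evaluate a pairwise independent hash function in linear time? The answer to all three is yes. We begin with (a), on which the other two depend.

\begin{thm}\label{jumpthm}
For every $\lambda>0$ there are a power of two $D\ge4$, constants $a_0$ and $c\in(0,1/2)$, and, for every $N=2^a$ with $a\ge a_0$, permutations $f_1,\ldots,f_D$ of $[N]$ with the following properties.
\begin{enumerate}
\item The operator $Tg(u):=D^{-1}\sum_j g(f_j(u))$ satisfies $\|Tg\|\le\lambda\|g\|$ for every $g\in\ell^2[N]$ of mean zero.
\item A single machine, given $j$ and $x\in\{0,1\}^N$, applies $f_j$ or $f_j^{-1}$ to $x$ in time $O(N)$.
\item If the input and output are in compressed form and $|x|\le w$, the time is $O(w^{1/4}N^{3/4}+N^{1-c})$.
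\end{enumerate}
\end{thm}

Part (3) is there for the sake of decoding. An iterative decoder runs for about $\log N$ rounds, so it cannot afford to scan the whole word in each round. The next theorem, which answers (b), is the main result.

\begin{thm}\label{codethm}
There are a constant $\beta>0$, linear maps $C_n:\ff_2^n\to\ff_2^{n'}$ with $n'\le 8n$ for all large $n$, and two machines running in time $O(n)$, such that the first computes $C_n(x)$ from $x$, and the second recovers $x$ from $n$ and any word within Hamming distance $\beta n$ of $C_n(x)$.
\end{thm}

The encoder and its transpose then settle (c).

\begin{thm}\label{hashthm}
There are a constant $K$ and a machine that, given $x\in\ff_2^n$ and a key $r\in\ff_2^{Kn}$, computes a string $h_r(x)\in\ff_2^n$ in time $O(n)$, such that for any $x\ne x'$ and a uniformly random key, the pair $(h_r(x),h_r(x'))$ is uniform on $\ff_2^n\times\ff_2^n$.
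\end{thm}

These running times are optimal up to constant factors, since the input has to be read. The constants are enormous, and we have made no attempt to reduce them.

\section{Related previous work}\label{review}
Good codes with encoding circuits of linear size go back to Gelfand, Dobrushin and Pinsker \cite{gdp}. Building on Tanner \cite{tanner} and on Sipser and Spielman \cite{ss}, Spielman \cite{spielman} obtained explicit codes with linear-time encoding and decoding on a random access machine. Neither a circuit nor a random access machine is charged for the distance that a bit travels, and simulating them on tapes loses logarithmic factors. Regan \cite{regan} discusses the role of such free communication in the search for superlinear lower bounds. To our knowledge, no good code was previously known to have a linear-time encoder, or a linear-time decoder, on a multitape machine. The recursion in Section \ref{codesec} is Spielman's, and the alternating decoder is Z\'emor's \cite{zemor}. Our contribution is a graph on which these can be run without random access.

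Several results point the other way. Bazzi and Mitter \cite{bm} proved that a good code cannot be encoded in linear time and sublinear space, so the linear space used by our encoder is necessary. Cook and Moshkovitz \cite{cm} showed that encoders with sequential access to the message cannot run in almost linear time and polylogarithmic space, although encoders with random access can.

Mansour, Nisan and Tiwari \cite{mnt} proved a quadratic time--space tradeoff for universal hashing, and conjectured that hashing $n$ bits costs order $n\log n$. Ishai, Kushilevitz, Ostrovsky and Sahai \cite{ikos} disproved this for circuits, and Druk and Ishai \cite{di} developed their construction further. It uses expanders, and so does not give a linear-time algorithm on tapes. Theorem \ref{hashthm} shows that the $n\log n$ bound fails on tapes too. The reduction in Section \ref{hashsec} is that of \cite{ikos,di}, with the distance amplification of \cite{abnnr}.

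The difficulty with tapes is that they severely restrict the flow of information. The computation graph of a machine is a union of boundedly many systems of nested arcs, a fact exploited by Paul, Pippenger, Szemer\'edi and Trotter \cite{ppst}. Galil, Kannan and Szemer\'edi \cite{gks} asked whether such graphs always have small separators. The answer is no, by Bourgain's construction of monotone expanders \cite{bourgain,by}; see Dvir and Wigderson \cite{dw} for the connection and \cite{jmrw} for a spectral amplification. That construction rests on growth in $SL_2(\mathbb{R})$ and is explicit in the sense of polynomial time. Here we need graphs that can be built and traversed in linear time, and in sublinear time on sparse inputs, and we do not use it. The elementary construction in \cite{dw} has slowly growing degree, and the absence of a simple probabilistic argument for constant degree is noted as recently as \cite{dvir}. Section \ref{monosec} supplies one.

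Our counting argument resembles one in \cite{cd}, where it is credited to Ganguly and Peres \cite{gp}. We use the theory of lifts. The converse to the mixing lemma (Lemma \ref{converse}), the union bound over connected sets, and derandomization by traces are adapted from Bilu and Linial \cite{bl}. Cyclic lifts with shifts spread over the whole group were studied in \cite{ackm,jmopt}. What is new here is that the shifts are confined to a very short arc. Such lifts are \emph{not} expanders, and two interleaved towers of them are needed.

\section{Proof sketch}\label{sketch}
Cut the tape into $n$ blocks and rotate each block by at most a fraction $1/n$ of its length. Cut it into many more blocks and repeat, with a correspondingly smaller fraction. A machine can perform all these rotations in one sweep, putting aside only the bits that wrap around. The fractions are summable, so the total cost is $O(N)$.

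If the rotations are random, the permutation involves only $O(N^{1/4}\log N)$ random bits, far too few for a union bound over all subsets of $[N]$. Our way around this resembles the argument of \cite{cd}. There, most sets expand for a deterministic reason, very small sets are dealt with by connectivity, and the remaining rogue sets are so few that a random bijection defeats them all. We make a similar three-way split at each scale, after a Fourier transform inside the blocks. A set of blocks that spans few edges is harmless whatever the rotations are. Small sets span few edges, because the graph has no short cycles. The remaining sets are few, and the random rotations defeat them all (Lemmas \ref{rogue} and \ref{tail}).

This takes care of functions that oscillate rapidly inside the blocks. A function that varies slowly is almost unchanged by a short rotation, so one tower of rotations leaves a rogue subspace on which nothing is gained. We therefore follow it by a second tower, whose scales fall between those of the first. As in \cite{cd}, the composition works because what is rogue for one step is not rogue for the next (Lemma \ref{angle}).

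\section{Proof of Theorem \ref{jumpthm}: expansion}\label{expsec}
Fix $\lambda\in(0,1)$. We will obtain the bound $3\lambda$ in part (1), which suffices. Let $q$ be a large power of two, depending only on $\lambda$.

A tuple $\sigma=(\sigma_1,\ldots,\sigma_q)$ of permutations of $[n]$ defines a $q$-regular bipartite multigraph $G$ on two copies of $[n]$, in which the edge $e=(j,u)$ joins $u$ on the left to $\sigma_j(u)$ on the right. Put $\rho(n):=\lceil\log\log n\rceil$. We call $\sigma$ \emph{tree-like} if $G$ has no cycle of length at most $2\rho(n)$, where two parallel edges count as a cycle.

Given $k$ and a \emph{shift} $t_e\in\zz_k$ for each edge, the \emph{lift} of $\sigma$ is the tuple
\[
\sigma_j'(u,x):=(\sigma_j(u),\ x-t_{(j,u)} \bmod k)
\]
of permutations of $[n]\times[k]$. We identify this set with $[nk]$ by $(u,x)\mapsto uk+x$. Let $\omega:=e^{2\pi i/k}$. For $\xi\in\zz_k$, let $|\xi|$ be the distance from $\xi$ to $0$, and let $V_\xi$ be the space of functions of the form $g(u)\omega^{\xi x}$. These spaces are orthogonal. The averaging operator of $\sigma'$ preserves $V_\xi$, and acts on $g$ by the matrix $M_\xi/q$, where
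\[
M_\xi(u,v):=\sum_{e\text{ from }u\text{ to }v}\omega^{-\xi t_e}.
\]
One step of the construction is the following.

\begin{prop}\label{liftprop}
Let $n$ and $k$ be powers of two, with $n$ sufficiently large in terms of $q$ and $n^3\le k\le n^{63}$. If $\sigma$ is tree-like, there are shifts $t_e\in[k/n]$ such that the lift is tree-like and $\|M_\xi\|\le\lambda q$ whenever $|\xi|>n^2$. They can be found in time polynomial in $n$.
\end{prop}

For the proof, let the $t_e$ be independent and uniform on $[k/n]$. Four lemmas are needed. The first reduces the norm of a matrix to the sums $M(A,B):=\sum_{u\in A,v\in B}M(u,v)$.

\begin{lmm}\label{converse}
Suppose that every row and column of $M$ has $\ell^1$ norm at most $q$, and that $|M(A,B)|\le\alpha\sqrt{|A||B|}$ for all $A$ and $B$. Then $\|M\|\le4(\alpha\ln q+1)$.
\end{lmm}
\begin{proof}
Let $g,h$ be nonnegative unit vectors, $A_s:=\{g>s\}$ and $B_t:=\{h>t\}$. Then
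\[
g^TMh=\int_0^\infty\!\!\int_0^\infty M(A_s,B_t)\,ds\,dt,\qquad \int_0^\infty s|A_s|\,ds=\int_0^\infty t|B_t|\,dt=\frac12.
\]
On the region $1/q\le t/s\le q$, bound the integrand by $\frac{\alpha}{2}(|A_s|s/t+|B_t|t/s)$. This contributes at most $\alpha\ln q$. On the region $t<s/q$, bound it by $q|A_s|$, and on the region $s<t/q$ by $q|B_t|$. Each contributes at most $1/2$. Finally, a complex unit vector is a combination, with coefficients $\pm1,\pm i$, of four nonnegative vectors whose norms sum to at most $2$.
\end{proof}

Let $A$ be a set of left vertices of $G$ and $B$ a set of right vertices, and let $\nu(A,B)$ be the number of edges between them. The \emph{size} of the pair is $|A|+|B|$. Call the pair \emph{rogue} if it induces a connected subgraph and $\nu(A,B)>2(|A|+|B|)$. The second lemma says that rogue pairs are large and scarce.

\begin{lmm}\label{rogue}
Every rogue pair has size greater than $\log n$, and there are at most $2nq^{2s}$ rogue pairs of size $s$.
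\end{lmm}
\begin{proof}
Repeatedly delete vertices of degree at most $2$ from the subgraph induced by a rogue pair. This cannot remove all the edges, so a subgraph of minimum degree at least $3$ remains. From any vertex of it there are more than $2^{\rho(n)}\ge\log n$ non-backtracking paths of length $\rho(n)$. Their endpoints are distinct because $\sigma$ is tree-like. For the count, note that a connected set of size $s$ is the range of a walk of length $2(s-1)$ around a spanning tree.
\end{proof}

The random shifts only have to deal with these pairs.

\begin{lmm}\label{tail}
Let $\kappa:=66+66\log(1/\lambda)$. If $q$ is large enough, $n\ge q$ and $|\xi|>n^2$, then $\pp(\|M_\xi\|>\lambda q/2)\le n^{-\kappa}$.
\end{lmm}
\begin{proof}
We show that with probability at least $1-n^{-\kappa}$,
\begin{equation}\label{disc}
|M_\xi(A,B)|\le3q^{2/3}\sqrt{|A||B|}\quad\text{for all }A,B.
\end{equation}
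By Lemma \ref{converse}, this is enough for large $q$. By the Cauchy--Schwarz inequality, we need only consider connected pairs. Let $s$ be the size of such a pair, and write $\nu=\nu(A,B)$. Always $\nu\le q\min(|A|,|B|)$. If the pair is not rogue, then also $\nu\le4\max(|A|,|B|)$. Hence $\nu\le2\sqrt{q|A||B|}$, and \eqref{disc} holds for every choice of shifts.

Now take a rogue pair. Summing a geometric series gives
\[
|\ee\,\omega^{-\xi t_e}|\le\frac{n}{k|\sin(\pi\xi/k)|}\le\frac{n}{2|\xi|}\le\frac1{2n},
\]
so $|\ee M_\xi(A,B)|\le\nu/(2n)\le\sqrt{|A||B|}$. Put $\theta:=q^{2/3}\sqrt{|A||B|}$. Hoeffding's inequality, applied to the real and imaginary parts, shows that $M_\xi(A,B)$ is within $2\theta$ of its mean except with probability
\[
4e^{-\theta^2/(2\nu)}\le4e^{-q^{1/3}s/4}.
\]
By Lemma \ref{rogue}, the chance that \eqref{disc} fails is therefore at most
\[
\sum_{s>\log n}8n\bigl(q^2e^{-q^{1/3}/4}\bigr)^s.
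\]
This is at most $n^{-\kappa}$ once $q^2e^{-q^{1/3}/4}\le2^{-\kappa-5}$.
\end{proof}

The fourth lemma allows the construction to be repeated. Let $X$ be the number of cycles of $G$, of length at most $4\rho(n)$, along which the alternating sum of the shifts is $0$ modulo $k$.

\begin{lmm}\label{girth}
For large $n$ we have $\ee X\le1/4$, and if $X=0$ then the lift is tree-like.
\end{lmm}
\begin{proof}
There are at most $2nq^{4\rho(n)}=n(\log n)^{O(1)}$ cycles to consider. Conditioning on all but one of its shifts shows that each is counted with probability at most $n/k\le n^{-2}$. This gives the first claim.

Since $nk\le n^{64}$, we have $\rho(nk)\le\rho(n)+6\le2\rho(n)$. So a cycle of length at most $2\rho(nk)$ in the lift projects to a closed non-backtracking walk in $G$ of length at most $4\rho(n)$, with alternating sum $0$. If this walk repeated a vertex, it would split into two closed walks, each containing a cycle, and one of these cycles would have length at most $2\rho(n)$. Thus the walk is a cycle, and $X>0$.
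\end{proof}

\begin{proof}[Proof of Proposition \ref{liftprop}]
Let $r:=33\log n$ and
\[
\Phi:=X+\sum_{|\xi|>n^2}(\lambda q)^{-2r}\operatorname{tr}\bigl((M_\xi M_\xi^*)^r\bigr).
\]
Any shifts with $\Phi<1$ have the required properties. Since $\|M_\xi\|\le q$ always, Lemma \ref{tail} bounds the mean of each term in the sum by $n2^{-2r}+n\lambda^{-2r}n^{-\kappa}=2n^{-65}$. There are at most $n^{63}$ terms, so $\ee\Phi\le1/2$.

To find the shifts, fix them one at a time. Each trace is a sum over at most $nq^{2r}=n^{O(1)}$ closed walks. Given some of the shifts, the conditional mean of the contribution of a walk is a product, over its edges, of averages of roots of unity. The conditional probability that a cycle is counted in $X$ is obtained by convolution on $\zz_k$. So conditional means of $\Phi$ can be computed to within $1/(8qn)$ in polynomial time. Choose for each of the $qn$ shifts the value with the smallest computed mean. Each choice raises the true conditional mean by at most $1/(4qn)$, and we end with $\Phi\le3/4$.
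\end{proof}

A tower of lifts needs a foundation, which we take from Margulis \cite{margulis}.

\begin{lmm}\label{base}
For all large $b$ there is a tree-like $q$-tuple of permutations of $[2^b]$.
\end{lmm}
\begin{proof}
The matrices $U=\bigl(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\bigr)$ and $V=\bigl(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\bigr)$ freely generate a free group, and hence so do $U^jVU^{-j}$ for $1\le j\le q$. With $s=\lfloor b/3\rfloor$, let the latter act by left multiplication on the kernel of $SL_2(\zz/2^s)\to SL_2(\zz/2)$, which has $2^{3s-3}$ elements. A cycle of length $\ell$ gives an integer matrix, different from the identity but congruent to it modulo $2^s$, with entries at most $e^{O_q(\ell)}$. So $\ell$ is at least a constant multiple of $b$, whereas $\rho(2^b)=\lceil\log b\rceil$. Take disjoint copies to reach size $2^b$.
\end{proof}

We now build the two towers. Let $n_m:=2^{4^m}$, so that $n_{m+1}=n_m^4$. Fix an even $m_0$ so large that Proposition \ref{liftprop} and Lemma \ref{base} apply from size $n_{m_0}$ on, and
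\begin{equation}\label{small}
\sum_{m\ge m_0}\frac{2\pi}{n_m}\le\lambda.
\end{equation}
Let $N\ge n_{m_0+2}$ be a power of two. A \emph{level} is an integer $m\ge m_0$ with $n_{m+1}\le N$. For $p\in\{0,1\}$, start from a fixed tree-like tuple on $[n_{m_0+p}]$, and go through the levels $m\equiv p\pmod 2$ in increasing order. At level $m$, use Proposition \ref{liftprop} to lift from $[n_m]$ to $[n_{m+2}]$ if $m+2$ is a level, and to $[N]$ otherwise. In both cases $n_m^3\le k\le n_m^{63}$. The result is a tuple of permutations of $[N]$, which we call \emph{tower $p$}. Let $T_p$ be its averaging operator.

Regard a function on $[n]$ as a function on $[N]$ that is constant on each of $n$ equal consecutive intervals. Let $F_m$ be the space obtained in this way from $[n_m]$, and let $E_m$ be the orthogonal projection onto it. Writing $V_{m,\xi}$ for the spaces $V_\xi$ of the lift at level $m$, we have the orthogonal decomposition
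\[
\ell^2[N]=F_{m_0+p}\oplus\bigoplus_{m\equiv p}\ \bigoplus_{\xi\ne0}V_{m,\xi},
\]
and $T_p$ preserves every summand. Let $Q_m$ be the projection onto the sum of the $V_{m,\xi}$ with $0<|\xi|\le n_m^2$, and put
\[
R_p:=\sum_{m\equiv p}Q_m,\qquad P_p:=E_{m_0+p}+R_p.
\]
The range of $P_p$ is the rogue subspace of tower $p$. It is clear that $T_p$ commutes with $P_p$ and $E_{m_0+p}$, and Proposition \ref{liftprop} gives
\begin{equation}\label{offrogue}
\|T_p(I-P_p)\|\le\lambda.
\end{equation}
Apart from the coarsest scale, the two rogue subspaces are nearly orthogonal.

\begin{lmm}\label{angle}
$\|P_0R_1\|\le\lambda$.
\end{lmm}
\begin{proof}
Take $g$ in the range of $Q_m$, viewed as a function on $[n]\times\zz_k$ with $n=n_m$. Let $\nabla g(u,x):=g(u,x+1)-g(u,x)$. On $V_{m,\xi}$ the operator $\nabla$ is multiplication by $\omega^\xi-1$, so $\|\nabla g\|\le(2\pi n^2/k)\|g\|$. The projection $E_{m+1}$ averages over intervals of $\ell=k/n^3$ consecutive values of $x$. At every point of such an interval, $|g-E_{m+1}g|^2$ is at most $\ell$ times the sum of $|\nabla g|^2$ over the interval. Hence $\|g-E_{m+1}g\|\le\ell\|\nabla g\|$, and so
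\[
\|(I-E_{m+1})Q_m\|\le2\pi/n_m.
\]
Let $S_m$ be the sum of the $Q_{m'}$ with $m'>m$ and $m'\not\equiv m\pmod 2$. This is an orthogonal projection whose range is orthogonal to $F_{m+1}$. Therefore $\|Q_mS_m\|=\|S_mQ_m\|\le2\pi/n_m$. Since $E_{m_0}R_1=0$,
\[
P_0R_1=\sum_{m\text{ even}}Q_mS_m+\sum_{m\text{ odd}}S_mQ_m,
\]
and the claim follows from \eqref{small}.
\end{proof}

To remove the coarsest scale, let $T_*$ be the average over the $n_{m_0+1}$ rotations of $[N]$ by multiples of $N/n_{m_0+1}$. Then $T_0T_1T_*$ is the averaging operator of $D_0:=q^2n_{m_0+1}$ permutations. Each is composed of a member of tower $0$, a member of tower $1$ and a rotation.

\begin{prop}\label{family}
If $g$ has mean zero, then $\|T_0T_1T_*g\|\le3\lambda\|g\|$.
\end{prop}
\begin{proof}
Let $g':=T_1T_*g$. The function $E_{m_0+1}T_*g$ is constant, and hence zero. So $E_{m_0+1}g'=0$, which means that $g'=R_1g'+(I-P_1)g'$. The second term has norm at most $\lambda\|g\|$ by \eqref{offrogue}. For the first, \eqref{offrogue} and Lemma \ref{angle} give
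\[
\|T_0R_1g'\|\le\|T_0(I-P_0)R_1g'\|+\|P_0R_1g'\|\le2\lambda\|g\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{jumpthm}, part (1)]
The shifts in Proposition \ref{family} are found in time $O(N^\gamma)$ for some $\gamma\ge1$. This is too slow, so we take a product of small copies. Let $d:=\lceil4\gamma\rceil$. Given a large $N=2^a$, write $N=N_1\cdots N_d$, where the $N_l$ are powers of two within a factor $2$ of $N^{1/d}$. Identify $[N]$ with $[N_1]\times\cdots\times[N_d]$ in lexicographic order. Let $f_1,\ldots,f_D$, with $D=D_0^d$, be all the maps that act on each coordinate by one of the permutations of Proposition \ref{family}. Their averaging operator is a tensor product of operators that fix the constants, preserve mean zero, and have norm at most $3\lambda$ on functions of mean zero. We may assume that $3\lambda\le 1$, and then the product has the same bound. All the shifts are now found in time $O(N^{1/4})$.
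\end{proof}

\section{Proof of Theorem \ref{jumpthm}: running time}\label{timesec}
It helps to separate the movement of data from the bookkeeping. Consider three stacks. A \emph{move} pops a specified number of symbols from one stack, pushing each in turn onto another. A \emph{program} is a list of moves. It \emph{realizes} $f$ if, started with a string $x$ on stack 1 (with $x(0)$ on top) and the other stacks empty, it ends with the result of applying $f$ to $x$ on stack 1. Let $\mu(u)$ be the number of moves in which the symbol $x(u)$ takes part.

\begin{lmm}\label{towerprog}
Each member of a tower on $[N]$, and each rotation used in $T_*$, is realized by a program of $O(N^{1/4})$ moves in which every $\mu(u)$ is even and $\sum_u\mu(u)^2=O(N)$.
\end{lmm}
\begin{proof}
A \emph{block} of level $m$ is one of the $n_m$ equal intervals of $[N]$. We describe how to \emph{ship} a block lying on top of stack 1. This means sending its symbols to stack 3 in the order in which they appear in the output, and leaving everything else as it was.

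The block consists of $k$ sub-blocks and has a shift $t<k/n_m$. Its sub-blocks must leave in the order $t,\ldots,k-1,0,\ldots,t-1$. So move the first $t$ sub-blocks to stack 2, and ship the other $k-t$ recursively. Then move the first $t$ back to stack 1, which restores their order, and ship them. At the last level the sub-blocks are single symbols, and the whole procedure is four moves.

The foundation of the tower permutes a bounded number of blocks. Take these in the order of their destinations. Uncover each by moving those above it to stack 2, ship it, and move the others back. A final move returns everything from stack 3 to stack 1, with the first symbol shipped on top. A rotation is treated as a foundation with no lifts.

The number of moves is $O(\sum_mn_m)=O(N^{1/4})$. Every symbol makes only round trips from stack 1, so $\mu$ is even. Let $Y_m$ be the set of positions lying in the first $t$ sub-blocks of their block of level $m$. Then
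\begin{equation}\label{wrap}
|Y_m|\le N/n_m,
\end{equation}
and $\mu\le O(1)+2\sum_m1_{Y_m}$. Hence $\|\mu\|\le\sqrt N\,(O(1)+2\sum_mn_m^{-1/2})=O(\sqrt N)$.
\end{proof}

\begin{lmm}\label{fullprog}
Each $f_j$ and $f_j^{-1}$ is realized by a program with $\sum_u\mu(u)^2=O(N)$ that a machine can write down in time $O(N^{1-1/(2d)})$.
\end{lmm}
\begin{proof}
Programs are composed by concatenation and inverted by running them backwards. So it is enough to treat a permutation from Lemma \ref{towerprog} acting on the coordinate $[N_l]$. The string is then a succession of arrays, each made of $N_l$ cells of equal length. Multiply the lengths in the program of Lemma \ref{towerprog} by the length of a cell. Each cell is moved an even number of times, so its contents keep their order. Run this program on the top array, move that array to stack 3, and continue with the next. At the end, move everything back.

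This adds $2$ to each $\mu(u)$. The number of moves is $O(N/N_l^{3/4})=O(N^{1-3/(4d)})$. The shifts and the program for one array are computed in time $O(N^{1/4})$, and then each move is written in time $(\log N)^{O(1)}$.
\end{proof}

Two remarks prepare for the compressed form. First, a string of length $\ell$ with $w$ ones has gaps satisfying $\sum(1+g_i)=\ell+1$. So its compressed length is of order at most
\begin{equation}\label{length}
\sum_{i=0}^w\log(2+g_i)=O\Bigl(\sum_{i=0}^w\sqrt{1+g_i}\Bigr)=O\bigl(\sqrt{(w+1)(\ell+1)}\bigr).
\end{equation}
Second, keep each binary counter on its own tape, without leading zeros and with the head at the least significant digit. Two counters can then be compared in time proportional to the shorter. A run of subtractions from a counter takes time proportional to its initial length plus the lengths of the numbers subtracted. Indeed, a borrow that travels beyond the digits of the subtracted number $g$ changes a $0$ to a $1$ at every place that it passes, while one subtraction creates only $O(\log(2+g))$ zeros. The same holds for a run of additions. In particular, conversion to and from compressed form takes linear time.

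\begin{proof}[Proof of Theorem \ref{jumpthm}, parts (2) and (3)]
Write the program of Lemma \ref{fullprog} on one tape, and keep the three stacks in compressed form on three others. To move $\ell$ symbols, load $\ell$ into a counter. Transfer gaps from source to target through a scratch tape, subtracting $g+1$ for each gap $g$, until the counter is at most the top gap. That gap is split in two, and the first gap transferred is added to the gap on top of the target. These two operations cost $O(\log N)$. By \eqref{length}, a move of $\ell_i$ symbols containing $w_i$ ones takes time $O(\log N+\sqrt{(w_i+1)(\ell_i+1)})$.

There are $J=O(N^{1-1/(2d)})$ moves, and the Cauchy--Schwarz inequality gives
\[
\sum_i\ell_i=\sum_u\mu(u)=O(N),\qquad\sum_iw_i=\sum_{u:\,x(u)=1}\mu(u)=O(\sqrt{wN}).
\]
By another application of it, the total time is
\[
O\Bigl(J\log N+\sqrt{(\sqrt{wN}+J)N}\Bigr)=O\bigl(w^{1/4}N^{3/4}+N^{1-1/(4d)}\bigr).
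\]
This is (3), with $c=1/(4d)$. Taking $w=N$ gives (2).
\end{proof}

The decoder will also need local operations on compressed strings.

\begin{lmm}\label{columns}
Fix $\phi:\{0,1\}^b\to\{0,1\}^{b'}$ with $\phi(0)=0$. Given $b$ compressed strings of length $N$, with at most $w$ ones in all, a machine can compute the $b'$ compressed strings obtained by applying $\phi$ at each position in time $O(\sqrt{(w+1)N})$.
\end{lmm}
\begin{proof}
For each input, keep a counter holding the number of zeros before its next one. The minimum $g$ of these counters is found in time $O(\log(2+g))$, and identifies the next nonzero column. Reload the counters equal to $g$, and subtract $g+1$ from the others. For each output, add $g$ to a counter holding its current gap. Then write out and clear that counter if $\phi$ gives a one in this column, and increment it otherwise. The successive values of $g$ are the gaps of the union of the inputs. So \eqref{length} and the remark on counters give the bound.
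\end{proof}

\section{Proof of Theorem \ref{codethm}}\label{codesec}
Put $\delta:=1/1000$, and take $D$, $a_0$ and the $f_j$ from Theorem \ref{jumpthm} with $\lambda=\delta/4$. Call $n$ \emph{admissible} if $n=DN$ with $N=2^a$ and $a\ge a_0$. Let $G$ now be the bipartite graph of $(f_1,\ldots,f_D)$. We use two standard consequences of its expansion.

\begin{lmm}\label{mixing}
Let $A$ and $B$ be sets of at most $\delta N/2$ vertices, on opposite sides of $G$. Then at most $|A|/4$ vertices have more than $\delta D$ edges to $A$, and $\nu(A,B)\le\delta D\max(|A|,|B|)$.
\end{lmm}
\begin{proof}
The number of edges from $v$ to $A$ is $D(|A|/N+g(v))$, where $\|g\|^2\le\lambda^2|A|$ by the bound on $T$ or on its adjoint. At most $4\lambda^2|A|/\delta^2=|A|/4$ vertices have $g(v)>\delta/2$. Summing over $B$ gives $\nu(A,B)\le D(|A||B|/N+\lambda\sqrt{|A||B|})$, which implies the second claim.
\end{proof}

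Fix a $(D/4)\times D$ binary matrix $H$ such that $|Hz|>D/16$ whenever $0<|z|\le2\delta D$. A random matrix has this property with positive probability: each $z$ fails with probability at most $e^{-D/32}$, and there are at most $(e/(2\delta))^{2\delta D}<e^{D/32}$ of them. For $s\in\ff_2^{D/4}$ there is at most one $z$ with $|z|\le\delta D$ and $|Hz+s|\le D/32$. Let $\phi(s)$ be this $z$, or $0$ if there is none. Note that $\phi(0)=0$.

Cut $x\in\ff_2^n$ into $D$ tracks of length $N$, and place bit $u$ of track $j$ on the edge $(j,u)$. For a vertex $v$, let $x_v\in\ff_2^D$ list the bits on its edges in order of $j$. The vectors $x_v$ for left vertices are the columns of the tracks. Those for right vertices are the columns after $f_j$ has been applied to track $j$. Define
\[
H_nx:=(Hx_v)_{v\in G}\in\ff_2^{n/2},
\]
stored as $D/2$ tracks. By Theorem \ref{jumpthm}, both $H_n$ and its transpose can be applied in time $O(n)$. The next lemma says that they can be used to locate errors in the same time.

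\begin{lmm}\label{reduce}
Let $w\le\delta^2n/4$. Suppose that a machine is given $s=H_ny+b$, where $|y|\le w$ and $|b|\le w$. In time $O(n)$ it can find a vector within distance $w/4$ of $y$. If it is known that $b=0$, it can find $y$ exactly in time $O(n)$.
\end{lmm}
\begin{proof}
Work in rounds, using the two sides of $G$ alternately. In a round, let $z\in\ff_2^n$ be the vector with $z_v=\phi(s_v)$ for all $v$ on the current side. Record $z$ as a correction, and add $H_nz$ to $s$. After round $r$ we have $s=H_ny^r+b$, where $y^r$ is $y$ plus the sum of the corrections so far. Let $A_r$ be the set of vertices $v$, on the side used in round $r$, with $y^r_v\ne0$.

If $|y^{r-1}_v|\le\delta D$ and $|b_v|\le D/32$, then $z_v=y^{r-1}_v$ and $v\notin A_r$. Hence
\[
|A_1|\le\frac{w}{\delta D}+\frac{32w}{D}\le\Lambda:=\frac{2w}{\delta D}\le\frac{\delta N}2.
\]
The vector $y^r$ is supported on edges meeting $A_r$. So if $|A_r|\le\Lambda$, Lemma \ref{mixing} gives
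\[
|A_{r+1}|\le\frac{|A_r|}4+\frac{32|b|}D\le\Lambda.
\]
By induction this holds for all $r$, and $|A_r|\le4^{1-r}\Lambda+43|b|/D$. A one in $y^{r+1}$ lies either on an edge between $A_r$ and $A_{r+1}$, or among the at most $\delta D$ bits just flipped at some vertex of $A_{r+1}$. By Lemma \ref{mixing} again,
\begin{equation}\label{decay}
|y^{r+1}|\le2\delta D\max(|A_r|,|A_{r+1}|)\le4^{2-r}w+86\delta|b|.
\end{equation}
Thus $|y^5|\le w/4$. Five rounds take time $O(n)$, which proves the first claim.

If $b=0$, then \eqref{decay} shows that $y^r=0$ after $O(\log n)$ rounds. It also shows that $s$ and $z$ have $O(4^{-r}n)$ ones during round $r$. Keep all tracks in compressed form. A round consists of boundedly many column operations and applications of the $f_j^{\pm1}$. By Lemma \ref{columns} and part (3) of Theorem \ref{jumpthm}, round $r$ takes time $O(4^{-r/4}n+n^{1-c})$, and these times sum to $O(n)$. Store the corrections on a stack, and add them up from the last to the first. The sum of those after round $r$ is $y^r$, so the additions obey the same bound. Their total is $y$.
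\end{proof}

\begin{proof}[Proof of Theorem \ref{codethm}]
Let $n_*$ be the least admissible length, and let $\beta:=\min(\delta^2/4,\,1/(2n_*))$. For admissible $n$ we define a code of length $4n$. Let $C_{n_*}(x):=(x,x,x,x)$, and for $n>n_*$ let
\begin{equation}\label{recursion}
C_n(x):=(x,\ z,\ H_{2n}z),\qquad\text{where }z=C_{n/2}(H_nx)\in\ff_2^{2n}.
\end{equation}
We correct $\beta n$ errors by induction on $n$. For $n=n_*$ there are none. Otherwise, let the received word be $(x+y,\ z+y',\ H_{2n}z+b)$. Its last two parts give $H_{2n}y'+b$. From this, the first claim of Lemma \ref{reduce} yields $z$ with at most $\beta n/4$ errors. By induction we recover $H_nx$ exactly. The first part of the received word now gives $H_ny$, and the second claim of Lemma \ref{reduce} yields $y$, and hence $x$.

Encoding and decoding each make one recursive call at length $n/2$, and do $O(n)$ other work. The strings that are needed after the call wait on a stack. So both take time $O(n)$. A message of any length $n\ge n_*$ is padded with zeros to an admissible length less than $2n$.
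\end{proof}

\section{Proof of Theorem \ref{hashthm}}\label{hashsec}
By padding the input and truncating the output, we may assume that $n$ is large and admissible. Let $L:=4n$, which is a power of two, and $\theta:=\beta/4$. Since $C_n$ corrects $\beta n$ errors, every nonzero codeword has more than $\theta L$ ones. Let $f_1',\ldots,f_{D'}'$ be the permutations of $[L]$ given by Theorem \ref{jumpthm} with $\lambda=\theta/2$. The key consists of $r_0\in\ff_2^n$ and $r_1,\ldots,r_{D'}\in\ff_2^L$. Given $x$, put $z:=C_n(x)$ and
\[
y(u):=\sum_{j=1}^{D'}r_j(u)\,z(f_j'(u)),\qquad g_r(x):=C_n^Ty,\qquad h_r(x):=g_r(x)+r_0.
\]
Transposing \eqref{recursion} gives
\[
C_n^T(y_1,y_2,y_3)=y_1+H_n^TC_{n/2}^T(y_2+H_{2n}^Ty_3).
\]
So $C_n^T$, and with it $h_r$, is computed in time $O(n)$. The map $g_r$ is linear, and $r_0$ is uniform and independent of it. The theorem therefore follows from the next lemma, applied to $x+x'$.

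\begin{lmm}\label{uniform}
For every $x\ne0$, the vector $g_r(x)$ is uniform on $\ff_2^n$.
\end{lmm}
\begin{proof}
Let $S$ be the support of $z$, and let $Z$ be the set of $u$ such that $f_j'(u)\notin S$ for all $j$. The averaging operator sends $1_S$ to a function that vanishes on $Z$. So $|Z|(|S|/L)^2\le(\theta/2)^2|S|$, which gives $|Z|\le\theta L/4$. The bits $y(u)$ with $u\notin Z$ are independent and uniform, and the others are zero. For any $x'\ne0$, the support of $C_n(x')$ is too large to lie in $Z$. Hence $\langle x',g_r(x)\rangle=\langle C_n(x'),y\rangle$ is a uniform bit. Thus every nontrivial Fourier coefficient of the law of $g_r(x)$ vanishes.
\end{proof}

\section{A different route to monotone expanders}\label{monosec}
The permutations of Proposition \ref{family} preserve order except at the few points that wrap around. Discarding those points gives the following theorem. The existence of such families is due to Bourgain \cite{bourgain,by}; only the proof is new.

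\begin{thm}\label{monothm}
There is a constant $K'$ such that for infinitely many $n$ there are $K'$ increasing partial maps from $[n]$ to $[n]$ under which the images of any set $S$ with $|S|\le n/2$ together cover at least $\frac{13}{12}|S|$ points.
\end{thm}
\begin{proof}
Take the $D_0$ permutations of Proposition \ref{family} with $\lambda=1/6$. Form a graph on $[N]$ with an edge from $u$ to $f(u)$ for each of these permutations $f$ and each $u$. By that proposition, and since each $f$ takes as many points into a set as out of it, the edge boundary of any set $A$ has size at least $D_0|A|(1-|A|/N)$.

Discard the edge from $u$ to $f(u)$ if either of the two tower factors of $f$ is applied at a point of one of its sets $Y_m$. By \eqref{wrap} and \eqref{small}, fewer than $D_0N/36$ edges are lost. Away from the sets $Y_m$, each factor is increasing on each of the boundedly many blocks of its foundation. So the remaining edges form a bounded number of increasing partial maps.

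Let $\partial$ count boundary edges in the remaining graph. Let $A$ be a maximal set with $|A|\le2N/3$ and $\partial A\le D_0|A|/6$. Its original boundary was at least $D_0|A|/3$, so $|A|\le N/6$. Now take a nonempty set $S$ disjoint from $A$, with $|S|\le N/2$. By maximality, $\partial(A\cup S)>D_0(|A|+|S|)/6$. Hence more than $D_0|S|/6$ edges join $S$ to points outside $A\cup S$. Degrees are at most $2D_0$, so there are at least $|S|/12$ such points. Restrict the partial maps and their inverses to the complement of $A$, relabel this set in increasing order, and add the identity map.
\end{proof}

\section{Applications and open problems}\label{open}
Lemma \ref{uniform} gives linear-time encoders on tapes that reach the Gilbert--Varshamov bound, as it does for circuits in \cite{di}. Fix $\varepsilon\in(0,1/2)$ and a rate $R<1-H_2(\varepsilon)$, where $H_2$ is the binary entropy, and restrict $g_r$ to messages supported on the first $\lfloor Rn\rfloor$ coordinates. By a union bound, for all but an exponentially small fraction of keys, every nonzero message is sent to a word of weight more than $\varepsilon n$. Similarly, Theorem \ref{hashthm} and the leftover hash lemma give a randomness extractor, with a seed of linear length, that runs in linear time on tapes.

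We do not know how to decode the Gilbert--Varshamov codes just described. Nor do we know how many tapes are really needed. Our machines use a fixed but large number, and it would be interesting to find a good code that can be encoded in linear time with only two.

Finally, the constants here rule out any practical use. Much of their size comes from the foundations of the towers and from the derandomization. Nested random rotations are themselves simple to implement with sequential reads and writes. How well do a few of them, with no further precautions, mix a file of realistic size?

\end{document}
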